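\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}_k^s}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[The Dirichlet problem for fractional Hessian equations]{The Dirichlet problem for the fractional Monge--Amp\`ere and $k$-Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirichlet problem for the fractional Monge--Amp\`ere operator of Caffarelli and Charro, and for every fractional $k$-Hessian operator, has a classical solution when the domain is uniformly convex, the data are smooth and the right-hand side is positive. The result holds for all $s\in(0,1)$ and in all dimensions. The main step is a semiconcavity estimate for degenerate nonlocal Bellman equations, which we obtain one chord of the domain at a time. We also show that no purely interior result of this kind is possible: with H\"older exterior data there are solutions with Pogorelov-type singularities, even in the plane.

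\smallskip
\noindent\textbf{2020 AMS Subj. Class.} 35R11, 35J96, 35B65, 35D40.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the regularity of solutions to fractional Hessian equations in bounded domains. These equations are built from one-dimensional fractional Laplacians. For $s\in(0,1)$, $N\ge2$, $y\in\R^N$ and a positive semidefinite matrix $M$ we set
\[
\I_yu(x)\coloneqq\int_\R\frac{u(x+\tau y)-u(x)}{|\tau|^{1+2s}}\,d\tau,
\qquad
L_Mu(x)\coloneqq\frac12\int_{\Sp}\I_{\sqrt M\omega}u(x)\,d\omega .
\]
Integrals that are singular at the origin are always principal values. If $M$ is invertible, $L_M$ has the kernel $(\det M)^{-1/2}|M^{-1/2}y|^{-N-2s}$.

Let $2\le k\le N$, let $\sigma_k(X)$ be the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $X$, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. The function $F=\sigma_k^{1/k}$ is concave in $\Gamma_k$, so that $F(X)=\inf_{M\in\M}\tr(MX)$ with $\M\coloneqq\{DF(X):X\in\Gamma_k\}$. The fractional $k$-Hessian operator is
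\begin{equation}\label{op}
\F u(x)\coloneqq\inf_{M\in\M}L_Mu(x).
\end{equation}
For $k=N$ we have $\M=\{M>0:\det M=N^{-N}\}$, and \eqref{op} is a multiple of the fractional Monge--Amp\`ere operator of Caffarelli and Charro \cite{CC}. For $k<N$ it was introduced by Wu \cite{W}. The family $\M$ contains arbitrarily degenerate matrices, so the regularity theory of \cite{CS1,CS2} does not apply. We study the problem
\begin{equation}\label{DP}
\begin{cases}
\F u=f&\text{in }\Omega,\\
u=g&\text{in }\R^N\setminus\Omega,
\end{cases}
\end{equation}
where from now on $\Omega$ is a bounded smooth domain whose boundary has positive principal curvatures. In the local case, the existence of classical solutions goes back to \cite{P,CY,CNS}.

\medskip

In the nonlocal case, regularity has been proved under global a priori bounds. In \cite{CC} it is shown, for $s>1/2$, that the fractional Monge--Amp\`ere equation with a positive right-hand side is locally uniformly elliptic at solutions that are Lipschitz and semiconcave in all of $\R^N$. Results of the same kind were obtained for an obstacle problem in \cite{JS}, for $k=2$ in \cite{W}, and for convex solutions in \cite{GJ}. Recently, Charro, Gonz\'alez and Soria-Carro \cite{CGS} proved uniform ellipticity for nonlocal $2$-Hessian equations under a nonlocal semiconcavity hypothesis.

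For equations posed in the whole space, such bounds come from comparing a solution with its translates. Solutions of \eqref{DP}, however, behave like $\dist(x,\partial\Omega)^s$ near the boundary, and in general they are neither globally Lipschitz nor globally semiconcave. To our knowledge, whether they are classical was an open question, even for $k=N=2$, $f\equiv1$ and $g\equiv0$. Our first result answers it. We call a bounded continuous function on $\R^N$ a \emph{classical solution} if near each point of $\Omega$ it is $C^{2s+\alpha}$ for some $\alpha>0$ and it satisfies the equation pointwise. We write $C^n_b$ for functions with bounded continuous derivatives up to order $n$.

\begin{theorem}\label{thm1}
Let $s\in(0,1)$, $2\le k\le N$, $g\in C^4_b(\R^N)$, and let $f\in C^2(\overline\Omega)$ be positive in $\Omega$. Then \eqref{DP} has a classical solution $u\in C^s(\R^N)$, and it is the only viscosity solution. Moreover, the equation is locally uniformly elliptic at $u$: on each compact subset of $\Omega$ the infimum in \eqref{op} can be restricted to matrices with $C^{-1}I\le M\le CI$.
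\end{theorem}

The exponent $s$ is optimal, since a multiple of $-(1-|x|^2)_+^s$ solves \eqref{DP} in the unit ball with $f\equiv1$ and $g\equiv0$.

Theorem \ref{thm1} rests on an estimate that needs no ellipticity. We write $d(x)\coloneqq\dist(x,\partial\Omega)$ for $x\in\R^N$.

\begin{theorem}\label{thm2}
Let $\{\mu_a\}_{a\in\mathcal A}$ be any family of probability measures on $\Sp$, and let $\|f_a\|_{C^2(\overline\Omega)}\le C_0$ for all $a$. Let $w$ be a classical solution of
\begin{equation}\label{bell}
\inf_{a\in\mathcal A}\Big\{\int_{\Sp}\I_\theta w\,d\mu_a(\theta)-f_a\Big\}=0\ \text{ in }\Omega,\qquad w=0\ \text{ in }\R^N\setminus\Omega .
\end{equation}
For every $\beta\in(1,1+s)$ there is $C=C(\Omega,s,\beta)$ such that $\|w\|_{C^s(\R^N)}\le CC_0$ and
\[
w(x+h)+w(x-h)-2w(x)\le CC_0\,|h|^\beta d(x)^{s-\beta},\qquad x\notin\partial\Omega,\ h\in\R^N .
\]
\end{theorem}

Since $1+s>2s$, the exponent $\beta$ can be taken larger than the order of the equation. Finally, we show that some smoothness of $g$ is necessary in Theorem \ref{thm1}.

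\begin{theorem}\label{thm3}
Let $s\in(0,1)$, $2\le k\le N$, $\gamma=2s(1-1/k)$ and $\Pi=\{x_1=\dots=x_{k-1}=0\}$. There is a bounded H\"older continuous function $g$, smooth away from $\Pi$, such that the viscosity solution of \eqref{DP} with $\Omega=B_1$ and $f\equiv1$ satisfies
\[
u=0\ \text{ on }\Pi,\qquad u(x)\ge c\dist(x,\Pi)^\gamma\ \text{ in }B_1,
\]
for some $c>0$. In particular, $u$ is not classical near any point of $\Pi\cap B_1$.
\end{theorem}

This construction is modelled on the local examples of Pogorelov \cite{P} and Urbas \cite{U}, which require $k\ge3$. Here the condition is $k>2s$. Thus, unlike the classical Monge--Amp\`ere equation, the fractional one has singular solutions in the plane, and they are not even Lipschitz.

\medskip

Our starting point is the work of Barrios, Del Pezzo, Quaas and Rossi \cite{BDQR} on the operator $\inf_{|\theta|=1}\I_\theta$ of \cite{DQR}; see also \cite{BGS,BGT}. They prove H\"older estimates by writing $\Omega$ as an intersection of balls and evaluating the barrier $(1-|x|^2)_+^m$ on each chord separately. The resulting gain is expressed through the distances to the ends of the chord. It is present in every direction, so the degeneracy of the operator does no harm.

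We apply this principle to the second differences of the solution. The natural weight $d^{s-\beta}$ is a supersolution near the boundary only for $\beta<1$, which is not enough when $s\ge1/2$. To go further we \emph{slide} the increment $h$ along the chord, by a change of variables in $\I_\theta$, until it is tangent to $\partial\Omega$ at both ends. The use of one weight in the interior and another in a boundary layer is borrowed from Krylov's treatment of degenerate second order Bellman equations \cite{K}.

\begin{remark}
We do not prove uniform ellipticity up to the boundary, nor interior regularity beyond $C^{2s+\alpha}$, and we do not determine the least regularity of $g$ for which Theorem \ref{thm1} holds.
\end{remark}

Section \ref{s2} contains the barriers, and Section \ref{s3} the proof of Theorem \ref{thm2}. Theorem \ref{thm1} is proved in Section \ref{s4} and Theorem \ref{thm3} in Section \ref{s5}. The letters $c$ and $C$ stand for positive constants whose values are not kept. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. We put $\kappa(\tau)\coloneqq|\tau|^{-1-2s}$.

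\section{Barriers along chords}\label{s2}

Fix $\rho\in C^\infty(\overline\Omega)$, positive in $\Omega$ and zero on $\partial\Omega$, such that $H\coloneqq-D^2\rho$ is positive definite on $\overline\Omega$. Then $\rho\approx d$ in $\Omega$. All powers of $\rho$, and all the weights below, are extended by zero outside $\Omega$. We write $\rho_h=\nabla\rho\cdot h$ and $H_{hh'}=Hh\cdot h'$. For $x\in\Omega$ we define
\[
\|h\|_x^2\coloneqq H_{hh}(x)+\frac{\rho_h(x)^2}{2\rho(x)},\qquad \delta(x,h)\coloneqq\frac{\|h\|_x}{\sqrt{\rho(x)}} .
\]
In a ball, $\delta$ is a multiple of the hyperbolic metric of the Klein model. By the concavity of $\rho$,
\begin{equation}\label{norm}
|h|\lesssim\|h\|_x\lesssim\rho(x)^{-1/2}|h|,\qquad \rho(x+h)\le\rho(x)\big(1+2\delta(x,h)\big).
\end{equation}
By Taylor's formula there is $\delta_0\in(0,1)$ such that $x\pm h\in\Omega$ whenever $\delta(x,h)\le\delta_0$.

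Given $x\in\Omega$ and $\theta\in\Sp$, let $y_\tau\coloneqq x+\tau\theta$ and let $(t_0,t_1)\ni0$ be the set of $\tau$ for which $y_\tau\in\Omega$. We call this interval the chord, we denote derivatives along it by primes, and we put
\[
\ell\coloneqq\min\{|t_0|,t_1\},\qquad\lambda\coloneqq t_1-t_0,\qquad p(\tau)\coloneqq\Big(1-\frac\tau{t_0}\Big)\Big(1-\frac\tau{t_1}\Big).
\]
Powers of $p$ are extended by zero outside the chord. We can write $\rho(y_\tau)=(\tau-t_0)(t_1-\tau)e(\tau)$. Here $-e$ is a second divided difference of $\rho$, so $e$ is an average of $H_{\theta\theta}/2$ over the chord, with $e\approx1$ and $|e'|+|e''|\lesssim1$. Hence, on the chord,
\begin{equation}\label{chord}
\rho(y_\tau)=\rho(x)\,p(\tau)\frac{e(\tau)}{e(0)},\qquad \ell^2\lesssim\rho(x)\approx\ell\lambda,\qquad \rho(y_\tau)\lesssim\lambda^2,\qquad|\rho_\theta(y_\tau)|\lesssim\lambda .
\end{equation}
Lines through interior points cross the boundary transversally: if $d(x)\ge d_0$, then
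\begin{equation}\label{trans}
d(y_\tau)\ge c(d_0)\min_{i=0,1}|\tau-t_i|,\qquad\tau\in\R .
\end{equation}
On the chord this follows from the factorization of $\rho$. Outside it, use that the supporting hyperplane at $y_{t_i}$ is at distance at least $d_0$ from $x$.

We will use the following identities \cite[Theorem 1]{D}. For every $R>0$, on the interval $(-R,R)$ of the real line,
\begin{equation}\label{getoor}
\I_1(R^2-t^2)_+^s=-c_s,\qquad \I_1(R^2-t^2)_+^{s-1}=0,
\end{equation}
where $c_s>0$ does not depend on $R$. Part (ii) of our first lemma is a version of \cite[Lemma 2.1]{BDQR} that includes negative exponents.

\begin{lemma}\label{l1}
\textup{(i)} If $-1<m\le s$, $0\le\varepsilon\le s/2$ and $0<r\le1/2$, then
\[
\int_{|\tau|>r\ell}p^m|\tau|^\varepsilon\kappa\,d\tau\le C(s,m,r)\,\ell^{\varepsilon-2s}.
\]
\textup{(ii)} If $s-1<m<s$, then $\int_\R(p^m-1)\kappa\,d\tau\le-c(s,m)\,\ell^{-2s}$.
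\end{lemma}

\begin{proof}
By scaling and reflection we may assume that $t_0=-1$ and $t_1=T\ge1$.

(i) If $m\ge0$, use $p\le1+|\tau|$ and $m+\varepsilon\le3s/2$. If $m<0$, use $p\ge1+\tau$ on $(-1,0)$ and $p\ge1-\tau/T$ on $(0,T)$, and split the second interval at $T/2$.

(ii) Let $\vartheta=s-m\in(0,1)$. By the inequality between weighted arithmetic and geometric means, $\Delta\coloneqq(1-\vartheta)p^s+\vartheta p^{s-1}-p^m$ is nonnegative, and on the chord it vanishes only where $p=1$. By \eqref{getoor}, $\int(p^m-1)\kappa\le-\int\Delta\,\kappa$. On $(-7/8,-3/4)$ we have $1/8\le p\le1/2$, and so $\Delta\ge c$ there.
\end{proof}

\begin{lemma}\label{l2}
Let $s-1<m<s$ and $C_1>0$. There are $c,\ell_0>0$ and $r_0\in(0,1/2)$ with the following property. If $\ell\le\ell_0$ and $\Psi$ is a positive function on the chord with $\Psi(0)=1$, $|(\log\Psi)'|\le C_1$ and $|(\log\Psi)''|\le C_1/\ell$, then
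\[
\int_{|\tau|>r\ell}(p^m\Psi-1)\kappa\,d\tau\le-c\,\ell^{-2s}\qquad\text{for all }0\le r\le r_0 .
\]
\end{lemma}

\begin{proof}
The function $G=p^m(\Psi-1)$ vanishes at $0$ and satisfies $|G''|\lesssim1/\ell$ for $|\tau|\le\ell/2$. Since chords have bounded length, $|G|\lesssim p^m|\tau|^{s/2}$. By Lemma \ref{l1}(i), $|\int G\kappa|\lesssim\ell^{1-2s}+\ell^{s/2-2s}$. Together with Lemma \ref{l1}(ii), this proves the case $r=0$ if $\ell_0$ is small. Since $|(p^m\Psi)''|\lesssim\ell^{-2}$ for $|\tau|\le\ell/2$, removing $\{|\tau|\le r\ell\}$ changes the integral by at most $Cr^{2-2s}\ell^{-2s}$.
\end{proof}

The next barrier will be used in the interior of $\Omega$.

\begin{lemma}\label{l3}
For $s-1<m<s$ there is $A>0$ such that $V\coloneqq\rho^m+A\mathbf 1_\Omega$ satisfies $\I_\theta V(x)\le-1$ for all $x\in\Omega$ and $\theta\in\Sp$.
\end{lemma}

\begin{proof}
We have $\I_\theta\rho^m(x)=\rho(x)^m\int(p^m\Psi-1)\kappa$ with $\Psi=(e/e(0))^m$. If $\ell\le\ell_0$, this is negative by Lemma \ref{l2}. If $\ell>\ell_0$, then $\rho(x)\approx1$, and it is bounded above by Lemma \ref{l1}(i) and Taylor's formula. Finally, $\I_\theta\mathbf 1_\Omega(x)=-(|t_0|^{-2s}+t_1^{-2s})/(2s)\le-c$.
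\end{proof}

We now let the increment slide along the chord. For $h\in\R^N$ and $\tau\in(t_0,t_1)$, the minimum
\[
n(\tau)\coloneqq\min_{\zeta\in\R}\|h+\zeta\theta\|_{y_\tau}
\]
is attained at
\[
\zeta^*(\tau)=-\frac{P}{D},\qquad P\coloneqq2\rho H_{h\theta}+\rho_h\rho_\theta,\qquad D\coloneqq2\rho H_{\theta\theta}+\rho_\theta^2,
\]
where everything is evaluated at $y_\tau$. This formula makes sense at $t_0$ and $t_1$ too, and there $h+\zeta^*\theta$ is tangent to $\partial\Omega$. The reason for our choice of norm is that $n$ is constant when $\rho$ is quadratic, and almost constant in general.

\begin{lemma}\label{l4}
Let $\delta=\delta(x,h)$. On the chord we have
\[
|\zeta^*(\tau)|\lesssim\delta(\ell+|\tau|),\qquad|(\zeta^*)'|\lesssim\delta .
\]
Moreover, either $n\equiv0$, or $|(\log n)'|\lesssim1$ and $|(\log n)''|\lesssim1/\lambda$.
\end{lemma}

\begin{proof}
Since $\rho'=\rho_\theta$, $\rho_\theta'=-H_{\theta\theta}$ and $\rho_h'=-H_{h\theta}$, we find $D'=2\rho H'_{\theta\theta}$. Hence $|D'|\lesssim D$. At the ends of the chord $D=\lambda^2e^2$, so $D\approx\lambda^2$ on the whole chord. By \eqref{chord}, $|D''|\lesssim\lambda\lesssim D/\lambda$.

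Next, $|h|\lesssim\delta\sqrt{\rho(x)}\lesssim\delta\lambda$ and $|\rho_h(x)|\lesssim\delta\rho(x)\lesssim\delta\ell\lambda$. Thus $|\rho_h|\lesssim\delta\lambda^2$ on the chord, and
\[
|P(0)|\lesssim\delta\ell\lambda^2,\qquad|P'|=|\rho_\theta H_{h\theta}-\rho_hH_{\theta\theta}+2\rho H'_{h\theta}|\lesssim\delta\lambda^2 .
\]
The bounds for $\zeta^*$ follow.

The function $n$ depends only on $h$ modulo $\theta$, and it vanishes if $h$ is parallel to $\theta$. So we may assume that $h\perp\theta$ and $|h|=1$. Expanding $2\rho n^2=2\rho H_{hh}+\rho_h^2-P^2/D$ gives $n^2=E/D$, where
\[
E\coloneqq2\rho G+H_{\omega\omega},\qquad G\coloneqq H_{hh}H_{\theta\theta}-H_{h\theta}^2\approx1,\qquad\omega\coloneqq\rho_\theta h-\rho_h\theta .
\]
Note that $E\approx\rho+\rho_\theta^2+\rho_h^2\gtrsim\lambda^2$. From $\omega'=-H_{\theta\theta}h+H_{h\theta}\theta$ we get $H\omega\cdot\omega'=-\rho_\theta G$. This cancels the term $2\rho'G$ in $E'$, and therefore
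\[
E'=2\rho G'+H'\omega\cdot\omega .
\]
Hence $|E'|\lesssim E$ and $|E''|\lesssim E+\sqrt E\lesssim E/\lambda$. With the bounds for $D$, this completes the proof.
\end{proof}

We extend $\zeta^*$ to $\R$ by its values at $t_0$ and $t_1$. Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. For $r\in(0,1/2)$ we set
\begin{equation}\label{slide}
\zeta(\tau)\coloneqq\chi\Big(\frac{|\tau|}{r\ell}\Big)\zeta^*(\tau),\qquad h_\tau\coloneqq h+\zeta(\tau)\theta .
\end{equation}
For $\tau\ge t_1$ the points $y_\tau\pm h_\tau$ lie on or beyond the supporting hyperplane at $y_{t_1}$, and likewise for $\tau\le t_0$. Thus
\begin{equation}\label{out}
y_\tau\pm h_\tau\notin\Omega\qquad\text{for }\tau\notin(t_0,t_1).
\end{equation}

\begin{lemma}\label{l5}
Let $s-1<m<s$, $1\le\beta<2$ and $W(y,h)\coloneqq\rho(y)^m\|h\|_y^\beta$. Then
\begin{align}\|h_\tau\|_{y_\tau}&\lesssim\|h\|_x&&\text{for }\tau\in(t_0,t_1),\label{hb}\\
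|\partial_\tau^2W(y_\tau,h)|&\lesssim W(x,h)\,\ell^{-2}&&\text{for }|\tau|\le\ell/2.\label{W2}
\end{align}
Moreover, there are $c,r_1,\rho_0>0$ such that, if $\rho(x)\le\rho_0$ and $0<r\le r_1$, then for all $\theta$ and $h$
\begin{equation}\label{gain}
\int_\R\big(W(y_\tau,h_\tau)-W(x,h)\big)\kappa\,d\tau\le-c\,W(x,h)\,\ell^{-2s}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $h\neq0$. Let $|\tau|\le\ell/2$ and $i=1,2$. By \eqref{chord},
\[
\rho\approx\rho(x),\quad|\rho^{(i)}|\lesssim\frac{\rho(x)}{\ell^{i}},\quad|\rho_h^{(i)}|\lesssim|h|\lesssim\frac{\|h\|_x\sqrt{\rho(x)}}{\ell^{i}},\quad|\rho_h-\rho_h(x)|\lesssim|h|\sqrt{\rho(x)} .
\]
Hence $\|h\|_{y_\tau}\approx\|h\|_x$ and $|\partial^i_\tau\|h\|_{y_\tau}^2|\lesssim\|h\|_x^2\ell^{-i}$, which gives \eqref{W2}.

By the convexity of the norm, $\|h_\tau\|_{y_\tau}\le\|h\|_{y_\tau}$ on the chord. For $|\tau|\ge r\ell$ we have $\|h_\tau\|_{y_\tau}=n(\tau)\lesssim n(0)\le\|h\|_x$ by Lemma \ref{l4}. This proves \eqref{hb}. It also shows, with \eqref{W2}, that the region $|\tau|<r\ell$ contributes at most $Cr^{2-2s}W(x,h)\ell^{-2s}$ to the integral in \eqref{gain}.

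For $|\tau|\ge r\ell$ we have $W(y_\tau,h_\tau)=\vartheta\,W(x,h)\,p^m\Psi$, where
\[
\vartheta=\Big(\frac{n(0)}{\|h\|_x}\Big)^\beta\in[0,1],\qquad\Psi=\Big(\frac e{e(0)}\Big)^m\Big(\frac n{n(0)}\Big)^\beta
\]
(take $\Psi=1$ if $n\equiv0$). By Lemma \ref{l4}, $\Psi$ satisfies the hypotheses of Lemma \ref{l2}, and $\ell\lesssim\sqrt{\rho_0}$ gives $\ell\le\ell_0$ if $\rho_0$ is small. So for $r\le r_0$,
\[
\int_{|\tau|>r\ell}(\vartheta p^m\Psi-1)\kappa=\vartheta\int_{|\tau|>r\ell}(p^m\Psi-1)\kappa-(1-\vartheta)\int_{|\tau|>r\ell}\kappa\le-c\,\ell^{-2s},
\]
with $c$ independent of $r$. It remains to choose $r_1$ small.
\end{proof}

\section{Semiconcavity for degenerate Bellman equations}\label{s3}

In this section $w$ is as in Theorem \ref{thm2}, and by homogeneity we take $C_0=1$. We begin with the size of $w$, following \cite{BDQR,BGS}.

\begin{lemma}\label{l6}
We have $|w|\le C\rho^s$ in $\R^N$.
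\end{lemma}

\begin{proof}
There is $R>0$ such that $\Omega\subset B_R(z-R\nu(z))$ for every $z\in\partial\Omega$, where $\nu$ is the outer normal. Let $b_z(x)=(R^2-|x-z+R\nu(z)|^2)_+^s$. By \eqref{getoor}, $\I_\theta b_z=-c_s$ in $\Omega$ for every $\theta\in\Sp$. At a positive maximum of $w-2b_z/c_s$ we would have $\I_\theta w\le-2$ for all $\theta$, against \eqref{bell}. A negative minimum of $w+2b_z/c_s$ is excluded in the same way. Given $x\in\Omega$, take $z$ closest to $x$; then $b_z(x)\le(2Rd(x))^s$.
\end{proof}

Let
\[
S_1(x,h)\coloneqq w(x+h)-w(x-h),\qquad S_2(x,h)\coloneqq w(x+h)+w(x-h)-2w(x).
\]
Lemma \ref{l6} and \eqref{norm} give, for every $h$ and $i=1,2$,
\begin{align}
|w(y\pm h)|+|S_i(y,h)|&\lesssim\rho(y)^s\big(1+\delta(y,h)\big)^s&&\text{if }y\in\Omega,\label{triv}\\
|S_i(y,h)|&\lesssim|h|^\beta d(y)^{s-\beta}&&\text{if }y\notin\overline\Omega,\ \beta\ge1.\label{ext}
\end{align}
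For \eqref{ext}, note that the left-hand side is $O(|h|^s)$ and vanishes unless $|h|\ge d(y)$.

\begin{proposition}\label{main}
Let $\beta_1=1$ and $\beta_2\in(1,1+s)$. For $i=1,2$,
\[
S_i(x,h)\le C\rho(x)^s\delta(x,h)^{\beta_i},\qquad x\in\Omega,\ h\in\R^N .
\]
\end{proposition}

\begin{proof}
We prove the case $i=1$ first and then the case $i=2$, by the same argument. Write $S=S_i$ and $\beta=\beta_i$.

\medskip
\noindent\emph{Step 1: the weights.} Since $\beta<2$, we can choose $m_0,m_1\in(s-1,s)$ with $m_1-\beta/2>m_0$ and $m_1>s-\beta/2$. Let $V$ be given by Lemma \ref{l3} with $m=m_0$, and set
\[
W_0=V(y)|h|^\beta,\qquad W_1=A_1\rho(y)^{m_1}\|h\|_y^\beta,\qquad W_2=\rho(y)^{s-\beta/2}\|h\|_y^\beta=\rho(y)^s\delta(y,h)^\beta .
\]
Fix $r$ and $\rho_0$ so that \eqref{gain} holds for both $m=m_1$ and $m=s-\beta/2$. By \eqref{norm} we can choose first $A_1$ large and then $\rho_1>0$ small so that, for $h\ne0$,
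\begin{equation}\label{glue}
W_0<W_1\ \text{ where }\rho\ge\rho_0,\qquad W_1<W_0\ \text{ where }0<\rho\le\rho_1 .
\end{equation}
For the second inequality we used $W_1\lesssim A_1\rho^{m_1-\beta/2}|h|^\beta$ and $m_1-\beta/2>m_0$.

By Lemma \ref{l4}, the function $\zeta$ in \eqref{slide} satisfies
\begin{equation}\label{zeta}
|\zeta(\tau)/\tau|+|\zeta'(\tau)|\le C\delta(x,h).
\end{equation}
Fix $\delta_1\le\delta_0$ so that the right-hand side is at most $1/2$ when $\delta(x,h)\le\delta_1$. We claim that
\[
\Phi\coloneqq S-K\min\{W_0,W_1\}-K'W_2\le0\qquad\text{in }\Omega\times\R^N
\]
if $K'$ is large and $K$ is large in terms of $K'$. This proves the proposition, because $W_1\lesssim W_2$. The constants $c$ and $C$ below do not depend on $K$ or $K'$.

\medskip
\noindent\emph{Step 2: use of the equation.} Suppose that $\sup\Phi>0$. By \eqref{triv}, for $K'$ large we have $\Phi\le0$ where $\delta\ge\delta_1$. Where $\delta<\delta_1$, $h$ is bounded and $\Phi\lesssim\rho^s$. Hence the supremum is attained at some $(x,h)\in\Omega\times\R^N$ with $h\ne0$ and $\delta\coloneqq\delta(x,h)<\delta_1$. In particular $x\pm h\in\Omega$.

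Choose $a\in\mathcal A$ almost optimal in \eqref{bell}, at $x-h$ if $i=1$ and at $x$ if $i=2$. At the remaining points use $\int\I_\theta w\,d\mu_a\ge f_a$. Since $\|f_a\|_{C^2}\le1$ and $\mu_a$ is a probability measure, we obtain
\begin{equation}\label{low}
\sup_{\theta\in\Sp}\I_\theta S(\cdot,h)(x)\ge-C|h|^i\ge-C|h|^\beta .
\end{equation}
We fix $\theta$ and prove an upper bound, uniform in $\theta$, that contradicts \eqref{low}.

\medskip
\noindent\emph{Step 3: the case $W_0(x,h)\le W_1(x,h)$.} By \eqref{glue}, $\rho(x)>\rho_1$, and so $\ell\ge d(x)\ge c$. For every $y\in\R^N$,
\[
S(y,h)-S(x,h)\le K\big(W_0(y,h)-W_0(x,h)\big)+K'\big(W_2(y,h)-W_2(x,h)\big)+|S(y,h)|\mathbf 1_{\R^N\setminus\Omega}(y).
\]
For $y\in\Omega$ this follows from $\Phi(y,h)\le\Phi(x,h)$, and for $y\notin\Omega$ from $\Phi(x,h)>0$.

We put $y=y_\tau$ and integrate against $\kappa$. By Lemma \ref{l3}, the first term contributes at most $-K|h|^\beta$. For $|\tau|\le\ell/2$ the last term vanishes and the second is controlled by \eqref{W2}. For $|\tau|>\ell/2$, both $W_2(y_\tau,h)$ and the last term are at most $C|h|^\beta d(y_\tau)^{s-\beta}$, by \eqref{norm} and \eqref{ext}. Since $-1<s-\beta<0$, \eqref{trans} shows that this bound has integral $O(|h|^\beta)$. Therefore
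\[
\I_\theta S(\cdot,h)(x)\le\big(-K+C(1+K')\big)|h|^\beta,
\]
which contradicts \eqref{low} when $K$ is large in terms of $K'$.

\medskip
\noindent\emph{Step 4: the case $W_1(x,h)<W_0(x,h)$.} Now $\rho(x)<\rho_0$, and we use the increment $h_\tau$ of \eqref{slide}. For every $\tau\in\R$,
\[
S(y_\tau,h_\tau)-S(x,h)\le K\big(W_1(y_\tau,h_\tau)-W_1(x,h)\big)+K'\big(W_2(y_\tau,h_\tau)-W_2(x,h)\big).
\]
On the chord this follows from the maximality of $(x,h)$. Outside it, $S(y_\tau,h_\tau)=0$ by \eqref{out}, and we use $\Phi(x,h)>0$. So \eqref{gain} yields
\begin{equation}\label{slid}
\int_\R\big(S(y_\tau,h_\tau)-S(x,h)\big)\kappa\,d\tau\le-cK'W_2(x,h)\,\ell^{-2s}.
\end{equation}

We compare this integral with $\I_\theta S(\cdot,h)(x)$. By \eqref{zeta}, the maps $\tau\mapsto\tau\pm\zeta(\tau)$ are increasing bi-Lipschitz bijections of $\R$, equal to the identity for $|\tau|\le r\ell/2$. We use them as changes of variables in $\I_\theta w(x\pm h)$. Setting
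\[
w_\pm\coloneqq w(y_\tau\pm h_\tau),\qquad\kappa_\pm\coloneqq\kappa(\tau\pm\zeta)(1\pm\zeta'),
\]
we get
\[
\I_\theta w(x\pm h)=\int_\R\big(w_\pm-w(x\pm h)\big)\kappa\,d\tau+\int_\R w_\pm(\kappa_\pm-\kappa)\,d\tau .
\]
Hence $\I_\theta S(\cdot,h)(x)$ equals the left-hand side of \eqref{slid} plus $\mathcal R_i$, where
\begin{align*}
\mathcal R_1&=\int_\R\big(w_+(\kappa_+-\kappa)-w_-(\kappa_--\kappa)\big)\,d\tau,\\
\mathcal R_2&=\int_\R\big((w_+-w_-)(\kappa_+-\kappa)+w_-(\kappa_++\kappa_--2\kappa)\big)\,d\tau .
\end{align*}
The integrands vanish for $|\tau|\le r\ell/2$ and, by \eqref{out}, outside the chord. Since $\kappa_\pm/\kappa=(1\pm\zeta/\tau)^{-1-2s}(1\pm\zeta')$, \eqref{zeta} gives
\[
|\kappa_\pm-\kappa|\lesssim\delta\kappa,\qquad|\kappa_++\kappa_--2\kappa|\lesssim\delta^2\kappa .
\]
By \eqref{hb} and \eqref{chord}, $\delta(y_\tau,h_\tau)\lesssim\delta p^{-1/2}$. So \eqref{triv} gives $|w_\pm|\lesssim\rho(x)^s(p^s+p^{s/2})$. When $i=2$, the case $i=1$ applied to $\pm h_\tau$ gives in addition $|w_+-w_-|\lesssim\delta\rho(x)^sp^{s-1/2}$. By Lemma \ref{l1}(i),
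\[
|\mathcal R_i|\lesssim\delta^i\rho(x)^s\ell^{-2s}\le W_2(x,h)\,\ell^{-2s}.
\]
We conclude that $\I_\theta S(\cdot,h)(x)\le(C-cK')W_2(x,h)\ell^{-2s}$. Finally, $\ell^2\lesssim\rho(x)$ implies $W_2(x,h)\ell^{-2s}\gtrsim\rho(x)^{-\beta/2}|h|^\beta\gtrsim|h|^\beta$. This contradicts \eqref{low} when $K'$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
In $\Omega$ we have $\delta(x,h)\lesssim|h|/d(x)$. So the bound for $S_2$ follows from Proposition \ref{main} in $\Omega$, and from \eqref{ext} outside $\overline\Omega$. If $x\in\Omega$ and $|h|\le d(x)$, Proposition \ref{main} gives $|S_1(x,h)|\lesssim|h|d(x)^{s-1}\le|h|^s$. Otherwise $|w(x\pm h)|\lesssim|h|^s$ by Lemma \ref{l6}. This is the $C^s$ estimate.
\end{proof}

\section{Dirichlet problem}\label{s4}

We recall some standard facts (see \cite{CNS}). The set $\Gamma_k$ is an open convex cone containing the positive definite matrices. The function $F$ is concave and $1$-homogeneous in $\Gamma_k$, it vanishes on $\partial\Gamma_k$, and $DF>0$. Consequently,
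\begin{equation}\label{dual}
\tr(MX)\ge F(X)>0\quad\text{and}\quad|X|\le\tr X\qquad\text{for }M\in\M,\ X\in\Gamma_k .
\end{equation}
Here $|X|$ is the Hilbert--Schmidt norm, and the last inequality comes from $\sigma_2(X)>0$. Taking $X=I$ gives $\tr M\ge1$. Let
\[
\M^j\coloneqq\{M\in\M:\tr M\le j\}.
\]
Taking $X=I+(j+1)^k\xi\otimes\xi$ with $|\xi|=1$, for which $F(X)\ge j+1$, we see that $M\ge(j+1)^{-k}I$ for $M\in\M^j$.

Since $\I_{ty}=t^{2s}\I_y$ for $t>0$, we can write
\[
L_M=\mm(M)\int_{\Sp}\I_\theta\,d\mu_M(\theta),\qquad\mm(M)\coloneqq\frac12\int_{\Sp}|\sqrt M\omega|^{2s}d\omega\approx(\tr M)^s,
\]
with $\mu_M$ a probability measure. In particular $\mm\ge c$ on $\M$.

We define viscosity solutions through the normalized operator
\[
\mathcal B\varphi(x)\coloneqq\inf_{M\in\M}\frac{L_M\varphi(x)-f(x)}{\mm(M)} .
\]
A bounded continuous function $v$ is a \emph{viscosity subsolution} if $\mathcal B\varphi(x)\ge0$ whenever $\varphi\in C^2_b(\R^N)$ and $v-\varphi$ has a global maximum at $x\in\Omega$. Supersolutions are defined with minima and the opposite inequality, and a solution is both. Classical solutions, and bounded continuous viscosity solutions in the usual sense of \cite{CS1,CC}, are solutions in this sense.

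For the truncated families we use the uniformly elliptic theory. Part (a) below follows from \cite{CS1,Mou}, see also \cite[Chapter 3]{FR}. Part (b) is the nonlocal Evans--Krylov theorem \cite{CS2}, in the form with a right-hand side proved in \cite{JX}; see also \cite{Se}.

\begin{theorem}\label{known}
Let $j$ be such that $\M^j\neq\emptyset$, and let $f$ be Lipschitz in $\overline\Omega$.

\textup{(a)} If $g$ is bounded and uniformly continuous, there is a bounded continuous viscosity solution, in the sense of \cite{CS1}, of $\inf_{M\in\M^j}L_Mu=f$ in $\Omega$ with $u=g$ in $\R^N\setminus\Omega$.

\textup{(b)} A bounded continuous viscosity solution of this equation in a ball $B_{2R}(x_0)\subset\Omega$ is classical there, and
\[
\|u\|_{C^{2s+\alpha}(B_R(x_0))}\le C\big(\|u\|_{L^\infty(\R^N)}+\|f\|_{C^{0,1}(\overline\Omega)}\big),
\]
where $\alpha>0$ and $C$ depend only on $N,k,s,j$ and $R$.
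\end{theorem}

Let $f$ and $g$ be as in Theorem \ref{thm1}. For large $j$, let $u_j$ be the classical solution given by Theorem \ref{known}. Then $w=u_j-g$ solves \eqref{bell} with $\mathcal A=\M^j$, the measures $\mu_M$, and $f_M=(f-L_Mg)/\mm(M)$. We have
\[
\|f_M\|_{C^2(\overline\Omega)}\lesssim\|f\|_{C^2(\overline\Omega)}+\|g\|_{C^4_b(\R^N)}.
\]
So Theorem \ref{thm2} applies with constants independent of $j$. We fix $\beta$ with $\max\{1,2s\}<\beta<1+s$.

\begin{lemma}\label{l7}
For each compact set $\mathcal K\subset\Omega$ there is $C_1$, independent of $j$, such that
\begin{equation}\label{add}
L_{M+\eta I}u_j(x)\le L_Mu_j(x)+C_1\eta^s\qquad\text{for all }x\in\mathcal K,\ M\ge0,\ \eta>0 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{par}
\I_{y+z}u_j(x)+\I_{y-z}u_j(x)-2\I_yu_j(x)\le C|z|^{2s},\qquad y,z\in\R^N .
\end{equation}
By homogeneity we may take $|z|=1$. The left-hand side equals $\int S(x+\tau y,\tau z)\kappa\,d\tau$, where $S(\xi,h)=u_j(\xi+h)+u_j(\xi-h)-2u_j(\xi)$. The region $|\tau|>1$ and the function $g$ give bounded contributions. By Theorem \ref{thm2}, it remains to bound
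\[
\int_{-1}^1|\tau|^{\beta-1-2s}\,d(x+\tau y)^{s-\beta}\,d\tau .
\]
If $|y|\le d(x)/2$, this is bounded because $\beta>2s$. Otherwise, with $\theta=y/|y|$, it is at most
\[
|y|^{2s-\beta}\int_\R|t|^{\beta-1-2s}\,d(x+t\theta)^{s-\beta}\,dt,
\]
which is bounded by \eqref{trans}, since $2s<\beta<1+s$. This proves \eqref{par}.

Let $Z$ and $Z'$ be independent standard Gaussian vectors in $\R^N$. Polar coordinates give $L_M=c(N,s)\,\mathbb E\,\I_{\sqrt MZ}$. The vectors $\sqrt MZ\pm\sqrt\eta Z'$ have the same law as $\sqrt{M+\eta I}\,Z$. So \eqref{add} follows by taking expectations in \eqref{par} with $y=\sqrt MZ$ and $z=\sqrt\eta Z'$.
\end{proof}

\begin{lemma}\label{l8}
For each compact set $\mathcal K\subset\Omega$ there is $j_0$ such that $\inf_{M\in\M^{j_0}}L_Mu_j=f$ in $\mathcal K$ for all $j\ge j_0$.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1/N)$ with $C_1\eta^s<(1-2^{-s/2})\min_{\mathcal K}f$. Let $j\ge2$, $x\in\mathcal K$, and let $M\in\M^j$ satisfy $L_Mu_j(x)\le2^{s/2}f(x)$. It suffices to bound $\tr M$ in terms of $\eta$. Put $Q=M/2+\eta I$. By \eqref{add},
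\begin{equation}\label{less}
L_Qu_j(x)\le2^{-s}L_Mu_j(x)+C_1\eta^s<f(x).
\end{equation}

The set $\Sigma=\{X\in\Gamma_k:F(X)=1\}$ is closed, and on it $\tr(QX)\ge\eta|X|$ by \eqref{dual}. So $\tr(QX)$ attains a minimum $t>0$ over $\Sigma$ at some $X_0$. By the Lagrange multiplier rule and Euler's identity, $Q=tDF(X_0)$, that is, $Q/t\in\M$.

If $t\ge1$, then $\tr(Q/t)\le j/2+1\le j$. Hence $L_Qu_j(x)=t^sL_{Q/t}u_j(x)\ge f(x)$, against \eqref{less}. Therefore $t<1$, which gives $|X_0|\le1/\eta$ and $\tr(MX_0)<2$. The set $\Sigma\cap\{|X|\le1/\eta\}$ is a compact subset of $\Gamma_k$, so $X_0-c(\eta)I\in\Gamma_k$ for some $c(\eta)>0$. By \eqref{dual}, $c(\eta)\tr M<\tr(MX_0)<2$.
\end{proof}

\begin{remark}
This proof uses only \eqref{add} and the equation at $x$, and it works equally well for the full family $\M$. For $s>1/2$, inequality \eqref{par} is immediate for globally Lipschitz and semiconcave functions. So the argument also gives strict ellipticity in that setting for every $k$, without assuming convexity.
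\end{remark}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Existence.} By Theorem \ref{thm2}, the functions $u_j$ are bounded in $C^s(\R^N)$. A subsequence converges uniformly to some $u\in C^s(\R^N)$ with $u=g$ outside $\Omega$. Let $\overline{B_{2R}(x_0)}\subset\Omega$. By Lemma \ref{l8} and Theorem \ref{known}(b), applied with $j_0$, the $u_j$ are bounded in $C^{2s+\alpha}(B_R(x_0))$ for some $\alpha>0$. Thus $u$ belongs to this space, and $\I_\theta u_j(x)\to\I_\theta u(x)$ uniformly in $\theta$ for $x\in B_R(x_0)$. In the limit, $L_Mu\ge f$ for every $M\in\M$ and $\inf_{M\in\M^{j_0}}L_Mu=f$ in $B_R(x_0)$. So $u$ is a classical solution and the equation is locally uniformly elliptic at $u$.

\emph{Uniqueness.} We prove that, for every viscosity subsolution $v$,
\begin{equation}\label{comp}
\sup_\Omega(v-u)\le\sup_{\R^N\setminus\Omega}(v-u).
\end{equation}
The same argument gives the corresponding inequality for $u-v$ when $v$ is a supersolution.

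The number $\I_\theta e^{-|\cdot|^2}(0)$ is negative and independent of $\theta$. By continuity and scaling, a multiple $b$ of $e^{-|x|^2/R^2}$, with $R$ large, satisfies $\I_\theta b\le-1$ in $\Omega$ for all $\theta\in\Sp$. Let $u^\varepsilon$ be a mollification of $u$. Then $u^\varepsilon\to u$ uniformly. Also $\I_\theta u^\varepsilon\to\I_\theta u$ locally uniformly in $\Omega$ and uniformly in $\theta$, so $\mathcal Bu^\varepsilon\to\mathcal Bu=0$ locally uniformly.

If \eqref{comp} fails, fix a small $\eta>0$. For all small $\varepsilon$, the function $v-u^\varepsilon-\eta b$ has a global maximum at a point $x_\varepsilon$ of a fixed compact subset of $\Omega$. Then
\[
0\le\mathcal B(u^\varepsilon+\eta b)(x_\varepsilon)\le\mathcal Bu^\varepsilon(x_\varepsilon)-\eta\to-\eta,
\]
a contradiction.
\end{proof}

\begin{remark}\label{buc}
Suppose that $g$ is only bounded and uniformly continuous, and let $g_n\in C^4_b(\R^N)$ converge uniformly to $g$. By \eqref{comp}, the corresponding classical solutions converge uniformly. Their limit is a viscosity solution by the usual stability argument, because $\mathcal B\varphi$ is continuous for $\varphi\in C_b^2(\R^N)$. Comparison with the approximations shows that it is the only viscosity solution, and that it lies above every subsolution that is at most $g$ outside $\Omega$.
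\end{remark}

\section{Singular solutions}\label{s5}

We write $x=(x',x'')\in\R^{k-1}\times\R^{N-k+1}$, so that $\Pi=\{x'=0\}$. Since $k\ge2>2s$, the exponent $\gamma=2s(1-1/k)$ satisfies
\[
\max\{0,2s-1\}<\gamma<2s .
\]
In \cite{BDQR} the power $|x|^\gamma$ is used, for $\gamma<2s-1$, as a supersolution in the radial direction. Above that threshold it is a subsolution in every direction. This is known \cite{BGT}, and we include the short proof.

\begin{lemma}\label{l9}
There is $c_\gamma>0$ such that $\I_y|x'|^\gamma\ge c_\gamma|x'|^{\gamma-2s}|y'|^{2s}$ for all $y\in\R^N$ and $x'\neq0$.
\end{lemma}

\begin{proof}
By scaling, assume that $|x'|=|y'|=1$. Since $z\mapsto z^{\gamma/2}$ is concave, $|x'+\tau y'|^\gamma+|x'-\tau y'|^\gamma$ is smallest when $y'=\pm x'$. In that case the substitutions $1+\tau=\pm e^t$ give
\[
\int_\R(|1+\tau|^\gamma-1)\kappa\,d\tau=2^{1-2s}\int_0^\infty\sinh\tfrac{(\gamma+1-2s)t}2\,\sinh\tfrac{\gamma t}2\,\Big[\big(\sinh\tfrac t2\big)^{-1-2s}+\big(\cosh\tfrac t2\big)^{-1-2s}\Big]dt,
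\]
which is positive.
\end{proof}

\begin{lemma}\label{l10}
There is a bounded H\"older continuous function $v$, smooth away from $\Pi$, such that $v=0$ on $\Pi$, $v\ge c|x'|^\gamma$ in $B_1$, and $\F v\ge1$ in $B_1\setminus\Pi$.
\end{lemma}

\begin{proof}
Let $\psi$ be smooth, bounded, nondecreasing and $1$-Lipschitz on $[0,\infty)$, with $\psi(t)=t$ for $t\le R$. For $R\ge2$ and $\varepsilon\in(0,1/2)$ we set
\[
a(x)=\psi(|x'|)^\gamma,\qquad q(x)=1-\varepsilon e^{-|x''|^2/R^2},\qquad v=aq .
\]
Fix $x\in B_1\setminus\Pi$ and $y\in\R^N$, and put $r=|x'|$, $P=|y'|/r$ and $Q=|y''|$.

Replacing $|x'|^\gamma$ by $a$ lowers $\I_y$ at $x$ by at most $CR^{\gamma-2s}|y'|^{2s}$. As $r<1$, we can fix $R$ so large that Lemma \ref{l9} gives $\I_ya(x)\ge\frac12c_\gamma r^\gamma P^{2s}$. As in the proof of \eqref{comp}, for $R$ large we also have $\I_yq(x)\ge c\,\varepsilon Q^{2s}$.

Let $\phi(t)=t$ for $t\le1$ and $\phi(t)=t^\gamma$ for $t\ge1$. Then
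\[
|a(x+\tau y)-a(x)|\lesssim r^\gamma\phi(|\tau|P),\qquad|q(x+\tau y)-q(x)|\lesssim\varepsilon\min\{|\tau|Q,1\}.
\]
The product rule for $\I_y$ therefore gives
\[
\I_yv(x)\ge r^\gamma\Big(\frac{c_\gamma}4P^{2s}+c\,\varepsilon Q^{2s}-C\varepsilon J(P,Q)\Big),\qquad J(P,Q)\coloneqq\int_\R\phi(|\tau|P)\min\{|\tau|Q,1\}\kappa\,d\tau .
\]
The function $J$ is continuous on $[0,\infty)^2$ and homogeneous of degree $2s$, and $J(0,1)=0$. So for every $\eta>0$ there is $C_\eta$ with $J\le\eta Q^{2s}+C_\eta P^{2s}$. Choosing first $\eta$ and then $\varepsilon$ small, we obtain
\[
\I_yv(x)\gtrsim r^\gamma(P^2+Q^2)^s=(Xy\cdot y)^s,\qquad X\coloneqq\diag\big(r^{(\gamma-2s)/s}I_{k-1},\,r^{\gamma/s}I_{N-k+1}\big).
\]
By the choice of $\gamma$, $\sigma_k(X)\ge r^{((k-1)(\gamma-2s)+\gamma)/s}=1$. Hence, by \eqref{dual}, for every $M\in\M$,
\[
L_Mv(x)\gtrsim\mm\big(\sqrt MX\sqrt M\big)\approx\big(\tr(MX)\big)^s\ge1 .
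\]
A large multiple of $v$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $g=v$, with $v$ as in Lemma \ref{l10}. Let $u$ be the viscosity solution given by Remark \ref{buc}, and let $u_n$ be the classical solutions with data $g_n\to g$. Since $\gamma<2$, no $C^2$ function touches $v$ from above at a point of $\Pi\cap B_1$. So $v$ is a viscosity subsolution, and $u\ge v$.

It remains to show that $u\le0$ on $\Pi$. As $t\to0^+$, the matrices $D\sigma_k(\diag(I_{k-1},tI_{N-k+1}))$ converge to the orthogonal projection $M_\Pi$ onto $\Pi$. They are positive multiples of elements of $\M$, and $M\mapsto L_Mu_n(x)$ is continuous. Hence $L_{M_\Pi}u_n\ge0$ in $B_1$. The operator $L_{M_\Pi}$ is a multiple of the fractional Laplacian of $\Pi$, so the maximum principle on $\Pi$ gives
\[
\sup_\Pi u_n\le\sup_{\Pi\setminus B_1}g_n\to0 .
\]
Thus $u=0$ on $\Pi$ and $u\ge c|x'|^\gamma$ in $B_1$. Since $\gamma<2s$, we have $\I_\theta u=+\infty$ on $\Pi\cap B_1$ for every direction $\theta\notin\Pi$, so $u$ is not classical there.
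\end{proof}

\begin{thebibliography}{99}

\bibitem{BDQR} B. Barrios, L. M. Del Pezzo, A. Quaas and J. D. Rossi, \emph{The evolution problem associated with the fractional first eigenvalue}, arXiv preprint, January 2023.

\bibitem{BGS} I. Birindelli, G. Galise and D. Schiera, \emph{Maximum principles and related problems for a class of nonlocal extremal operators}, Ann. Mat. Pura Appl. 201 (2022); arXiv:2107.07303.

\bibitem{BGT} I. Birindelli, G. Galise and E. Topp, \emph{Fractional truncated Laplacians: representation formula, fundamental solutions and applications}, NoDEA 29 (2022).

\bibitem{CC} L. Caffarelli and F. Charro, \emph{On a fractional Monge--Amp\`ere operator}, Ann. PDE 1 (2015).

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985), 261--301.

\bibitem{CS1} L. Caffarelli and L. Silvestre, \emph{Regularity theory for fully nonlinear integro-differential equations}, Comm. Pure Appl. Math. 62 (2009), 597--638.

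\bibitem{CS2} L. Caffarelli and L. Silvestre, \emph{The Evans--Krylov theorem for nonlocal fully nonlinear equations}, Ann. of Math. 174 (2011), 1163--1187.

\bibitem{CGS} F. Charro, M. d. M. Gonz\'alez and M. Soria-Carro, \emph{A geometric approach to nonlocal $2$-Hessian equations}, arXiv:2609.10195.

\bibitem{CY} S. Y. Cheng and S. T. Yau, \emph{On the regularity of the Monge--Amp\`ere equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$}, Comm. Pure Appl. Math. 30 (1977), 41--68.

\bibitem{DQR} L. M. Del Pezzo, A. Quaas and J. D. Rossi, \emph{Fractional convexity}, Math. Ann. 383 (2022).

\bibitem{D} B. Dyda, \emph{Fractional calculus for power functions and eigenvalues of the fractional Laplacian}, Fract. Calc. Appl. Anal. 15 (2012), 536--555.

\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Birkh\"auser, 2024.

\bibitem{GJ} Z. Gan and H. Jiao, arXiv preprint on the strict ellipticity of fractional $k$-Hessian operators.

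\bibitem{JS} Y. Jhaveri and P. R. Stinga, \emph{The obstacle problem for a fractional Monge--Amp\`ere equation}, Comm. Partial Differential Equations 45 (2020).

\bibitem{JX} T. Jin and J. Xiong, \emph{Schauder estimates for nonlocal fully nonlinear equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1375--1407.

\bibitem{K} N. V. Krylov, \emph{Smoothness of the payoff function for a controllable diffusion process in a domain}, Math. USSR-Izv. 34 (1990), 65--95.

\bibitem{Mou} C. Mou, \emph{Perron's method for nonlocal fully nonlinear equations}, Anal. PDE 10 (2017), 1227--1254.

\bibitem{P} A. V. Pogorelov, \emph{The Minkowski Multidimensional Problem}, Winston, 1978.

\bibitem{Se} J. Serra, \emph{$C^{\sigma+\alpha}$ regularity for concave nonlocal fully nonlinear elliptic equations with rough kernels}, Calc. Var. Partial Differential Equations 54 (2015), 3571--3601.

\bibitem{U} J. Urbas, \emph{On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. 39 (1990), 355--382.

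\bibitem{W} Y. Wu, \emph{Fractional analogue of $k$-Hessian operators}, arXiv preprint.

\end{thebibliography}

\end{document}
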